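# Immortal Ricci flows on exotic K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper constructs Ricci flows without finite-time singularities on exotic 4-manifolds. Infinitely many smooth structures on the K3 surface, none of them complex or symplectic, are shown to carry an open set of metrics whose Ricci flows exist for all time with bounded curvature. After rescaling, these flows collapse to hyperbolic 3-orbifolds, and their curvature concentrates in sixteen Taub–NUT and eight Atiyah–Hitchin bubbles. The proof rests on a parabolic gluing theorem in which the Taub–NUT bubbles are free to move. The same theorem gives a converse to the parabolic Hitchin–Thorpe inequality: every closed, simply-connected, spin 4-manifold with $2\chi\ge 3|\sigma|>0$ is homeomorphic to one carrying such flows.

## 1. Introduction

A Ricci flow which exists for all positive times is called *immortal*. In dimension three, the part of a manifold that survives forever, viewed at the scale $\sqrt t$, displays the geometric pieces of the manifold [P03]. If the flow is to give comparable information about smooth structures in dimension four, one must know which smooth 4-manifolds carry immortal flows, and what these flows converge to.

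Much of what is known takes the form of obstructions. These concern the volume-normalized flow, which is called *nonsingular* if it exists for all time with uniformly bounded curvature. Fang, Zhang and Zhang [FZZ08] proved versions of the Hitchin–Thorpe inequality for nonsingular flows, and Ishida [I08] showed that their existence depends on the smooth structure. Baldauf [Ba22] settled the case of equality for simply-connected spin manifolds, and deduced that an exotic K3 surface has no nonsingular normalized flow.

These theorems do not say what the singularities look like. Nor do they say whether the singularities must occur in finite time, where they would call for surgery. The exotic K3s with a complex structure are minimal elliptic surfaces, on which the Kähler–Ricci flow is immortal [TZ06, ST07]. No immortal flow seems to have been known on any other exotic K3.

**1.1. Exotic K3s.** The main result of this paper is that such flows exist and are stable (Theorem 5.5). There are infinitely many pairwise non-diffeomorphic manifolds $M$, homeomorphic to K3 and admitting no complex or symplectic structure, each carrying a nonempty open set of metrics whose Ricci flows are immortal. These flows satisfy

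$$\sup_{M\times[0,\infty)}|\mathrm{Rm}|<\infty,\qquad \Big(M,\frac{g(t)}{4t}\Big)\longrightarrow B,$$

where $B$ is a closed hyperbolic 3-orbifold and the convergence is in the Gromov–Hausdorff sense. Because the set of initial metrics is open, a theory of generic Ricci flow in dimension four must account for these limits. At finite times, the corresponding conclusion for blowdowns of spheres was recently obtained by Kim and Ozuch [KO26].

For these flows, the singularities predicted by [Ba22] can be described completely (Corollary 5.6). They occur at infinite time and at exactly 24 points, of which sixteen are modeled on the Taub–NUT metric and eight on the Atiyah–Hitchin metric. The expectation that such ALF metrics arise as infinite-time singularity models is recorded in [KO25].

**1.2. The Hitchin–Thorpe inequality.** The Euler characteristic $\chi$ and signature $\sigma$ of a closed 4-manifold satisfy

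$$2\chi\ge 3|\sigma|$$

whenever there is an immortal flow along which the positive part of the scalar curvature tends to zero in $L^2$. This follows from the method of [FZZ08, ZZ09]. The converse is proven here, up to homeomorphism, for all simply-connected spin manifolds of nonzero signature (Theorem 5.3). These are the manifolds on which the index theorem supplies the harmonic spinors of [Ba22]. Moreover, every closed, simply-connected, spin 4-manifold carries an open set of immortal flows after connected sum with enough copies of $S^2\times S^2$ (Corollary 5.4).

**1.3. Instantons.** Both results come from one gluing theorem (Theorem 4.1). If $\gamma$ is a hyperbolic metric in dimension three, then

$$4t\gamma+d\theta^2$$

is a Ricci flow whose base expands while the circle keeps its length. The theorem inserts Taub–NUT and Atiyah–Hitchin spaces of fixed size into a twisted version of this flow.

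The geometric picture is taken from Foscolo's construction of hyperkähler metrics on K3 over the flat orbifold $T^3/\pm1$ [Fo19]. Parabolic gluing with Eguchi–Hanson bubbles, and the use of Liouville theorems to obtain the linear estimate, go back to Brendle–Kapouleas [BK17] and Deruelle–Ozuch [DO24]. Related results on the long-time behavior of the flow are in [Kn09, Lo25].

Two further ingredients are needed. First, Taub–NUT has translational zero modes, so the bubbles drift, and the usual weighted estimates do not keep them from colliding. The zero modes are odd under the inversion of Taub–NUT. The odd part of the solution is shown to obey a better estimate, which makes the drift integrable on the scale of the base. Second, the base must be made hyperbolic without creating a fundamental group or losing the Seiberg–Witten invariants. A single torus surgery achieves this (Proposition 5.2).

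## 2. Preliminaries

Throughout, $\Delta=-\nabla^*\nabla$. The Lichnerowicz Laplacian on symmetric 2-tensors is $\Delta_Lh=\Delta h+2\mathrm{Rm}(h)-\mathrm{Ric}\circ h-h\circ\mathrm{Ric}$, with the convention $\mathrm{Rm}(g)=\mathrm{Ric}$.

**2.1. Two gravitational instantons.** For $k\in\mathbb Z$, let $V=1+k/(2|x|)$ on $\mathbb R^3\setminus 0$. Let $P_k\to\mathbb R^3\setminus0$ be the principal circle bundle with connection $\eta$ satisfying $d\eta=*dV$. Rotations and dilations lift to $P_k$ preserving $\eta$. Where $V>0$, the Gibbons–Hawking metric and its Kähler forms are

$$g=V\,dx^2+V^{-1}\eta^2,\qquad \omega_a=dx_a\wedge\eta+V*dx_a,\qquad a=1,2,3.\tag{2.1}$$

The corresponding complex structures are denoted $J_a$. The map $x\mapsto-x$ lifts to an isometry $j$ with $j^*\eta=-\eta$, $j^*\omega_a=\omega_a$ and $j^4=1$.

For $k=1$, the metric extends over the origin to the complete *Taub–NUT* metric on $\mathbb R^4$.

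The *Atiyah–Hitchin* manifold is a complete hyperkähler manifold whose end is that of $P_{-4}/j$. Its metric agrees there with (2.1) up to errors which decay exponentially with all derivatives. Its fundamental group is $\mathbb Z_2$, generated by the circle fiber. The group $\mathrm{SO}(3)$ acts on it isometrically, with principal isotropy group $\mathbb Z_2\times\mathbb Z_2$. See [AH88] and [Fo19, §3].

Let $(N,g_N)$ be either of these two spaces. Fix a large constant $r_1$ and put $\rho=\max(r_1,|x|)$, with $\rho=r_1$ on the compact core. The volume growth is cubic, and $|\mathrm{Rm}|\le C\rho^{-3}$. The notation $A=O(\phi)$ will always mean that

$$|\nabla^iA|\le C_i\,\phi\,\rho^{-i}\qquad\text{for all } i\ge0.$$

Over a ball of radius $\rho/2$ in the end, unwrapping the fibers and rescaling by $\rho^{-2}$ gives a metric smoothly close to a flat one. Interior estimates therefore hold at the scale $\rho$ with uniform constants.

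On Taub–NUT, let $U$ generate the circle action. The form $dU^\flat=d(V^{-1}\eta)$ is closed and anti-self-dual, and $\nabla x_a=\pm J_aU$. The *translation modes* are

$$\xi_a=\mathcal L_{\nabla x_a}g_N=\pm\,dU^\flat(J_a\cdot,\cdot).\tag{2.2}$$

They satisfy $\xi_a=O(\rho^{-2})$ and $j^*\xi_a=-\xi_a$. Let $\mathcal K$ be their span. Choose smooth tensors $\xi_a^*$, supported in $\{|x|<r_1\}$, with $j^*\xi_a^*=-\xi_a^*$ and $\int_N\langle\xi_a,\xi_b^*\rangle=\delta_{ab}$. Define a projection onto $\mathcal K$ by

$$\Pi h=\sum_a\Big(\int_N\langle h,\xi_a^*\rangle\Big)\xi_a.\tag{2.3}$$

A tensor is called *odd* if its average over the group generated by $j$ vanishes. For any $h$, the tensor $h^\sharp=h-j^*h$ is odd, and $\Pi h^\sharp=(\Pi h)^\sharp=2\Pi h$. On the Atiyah–Hitchin manifold, set $\mathcal K=0$ and $\Pi=0$.

**2.2. Configurations.** A *configuration* consists of the following data.

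1. A closed, connected 3-orbifold $B$ whose singular set is a nonempty finite set of *cone points*, modeled on $\mathbb R^3/\pm1$.
2. A finite set of regular points, called *nuts*. The set of all nuts and cone points is denoted $S$.
3. A circle bundle $P\to B\setminus S$ with structure group $\mathrm O(2)$ and orientable total space.
4. A chart centered at each point of $S$, and an isomorphism over it of $P$ with $P_1$ at a nut, or with $P_{-4}/j$ at a cone point.

Gluing in Taub–NUT at each nut and Atiyah–Hitchin at each cone point produces a closed, orientable 4-manifold $M$, the *total space*. The instanton at $q\in S$ is denoted $N_q$.

The orientation cover of $B$ is a closed 3-manifold $Y$ with an involution $\iota$. The configuration is called *hyperbolic* if $Y$ admits a hyperbolic metric. Smooth actions of finite groups on closed hyperbolic 3-manifolds are smoothly conjugate to isometric actions [DL09]. Hence in this case $B$ itself has a metric $\gamma$ of curvature $-1$.

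If $c\subset B\setminus S$ is an orientation-preserving knot, its preimage $T_c\subset M$ is a torus with a neighborhood $S^1\times\nu(c)$. One may replace the solid torus $\nu(c)$ by any compact, orientable 3-manifold with torus boundary, and extend $P$ as a product. The result is a new configuration. Write $|B|$ for the underlying topological space of $B$.

**Lemma 2.4.** *Suppose a configuration has at least one nut, and let $c$ be an orientation-preserving knot in $B\setminus S$ or the empty set. Then projection induces an isomorphism $\pi_1(M\setminus T_c)\cong\pi_1(|B|\setminus c)$.*

*Proof.* Apply van Kampen's theorem. Gluing in Taub–NUT kills the fiber. The fundamental group of the bundle modulo the fiber is $\pi_1(B\setminus(S\cup c))$. The fiber generates the fundamental group of the Atiyah–Hitchin manifold, so, modulo the fiber, gluing in that manifold kills exactly the fundamental group of the link $\mathbb{RP}^2$. Filling in the cone point has the same effect. ∎

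**Example 2.5** (The K3 surface). Foscolo [Fo19, Thm. 1.1 and §§4–6] constructs hyperkähler metrics on K3 by gluing ALF spaces into a circle bundle over the punctured orbifold $T^3/\pm1$. One may take eight Atiyah–Hitchin and sixteen Taub–NUT spaces. Thus the K3 surface $X$ is the total space of a configuration with $B=T^3/\pm1$ and sixteen nuts. All the instantons have their hyperkähler orientation. The preimage of an arc joining two nuts is therefore a sphere of self-intersection $-2$.

Write $T^3=T^2\times S^1$, and let $z\subset B$ be the image of $\{p\}\times S^1$ for a generic $p$. The space $|B|\setminus z$ projects to the open disk $(T^2\setminus\{\pm p\})/\pm1$. The fibers are circles, except over four points, where they are intervals. Hence its fundamental group is generated by a circle fiber, which can be contracted through an interval. By Lemma 2.4, $X\setminus T_z$ is simply-connected. In particular, $T_z$ is homologically essential.

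## 3. Liouville theorems

This section classifies the ancient solutions of the linearized flow on the two instantons. Fix $0<\delta<1$. The tensors considered satisfy one of the two conditions

$$|h|\le C\rho^{-\delta},\qquad\text{or}\qquad N\text{ is Taub–NUT},\ \ h\text{ is odd},\ \ |h|\le C\rho^{1-\delta}.\tag{3.1}$$

On a hyperkähler 4-manifold, every symmetric 2-tensor is uniquely of the form

$$h=ug+\sum_a\beta_a(J_a\cdot,\cdot),$$

with $u$ a function and $\beta_a$ anti-self-dual 2-forms. The decomposition is parallel, and $-\Delta_L$ acts on $u$ and $\beta_a$ as the Hodge Laplacian. In particular, $\Delta_L\le0$ on $L^2$, and $\Delta_L\xi_a=0$. This is the four-dimensional form of the stability of metrics with parallel spinors [DWW05].

**Lemma 3.2** (Static solutions). *If $\Delta_Lh=0$ and $h$ satisfies (3.1), then $h\in\mathcal K$.*

*Proof.* Interior estimates give $|\nabla h|\le C\rho^{-\delta}$. Hence $du$ and $d^*\beta_a$ are harmonic 1-forms tending to zero at infinity. They vanish by Bochner's formula and the maximum principle. So $u$ is constant, and therefore zero by (3.1), and each $\beta_a$ is closed.

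Consider first a closed anti-self-dual form $\beta$ with $|\beta|\le C\rho^{-\delta}$. The refined Kato inequality $|\nabla\beta|^2\ge\frac32|\nabla|\beta||^2$ of [Se91] and Bochner's formula give

$$\Delta|\beta|^{1/2}\ge-C\rho^{-3}|\beta|^{1/2}$$

where $\beta\ne0$. For $0<s<1$, one has $\Delta\rho^{-s}=-(s(1-s)+o(1))\rho^{-s-2}$. Thus $\rho^{-s}$ is a positive supersolution far out on the end. Compare $|\beta|^{1/2}$ with $C'\rho^{-7/8}+\varepsilon\rho^{-\delta/4}$ and let $\varepsilon\to0$. This gives $|\beta|\le C\rho^{-7/4}$, so $\beta\in L^2$.

By [Hi00, Thm. 3 and §4.2], the $L^2$ harmonic forms on Taub–NUT are the multiples of $dU^\flat$, and those on the Atiyah–Hitchin manifold are $\mathrm{SO}(3)$-invariant. In the latter case, the isotropy group $\mathbb Z_2\times\mathbb Z_2$ acts on $\Lambda^-$ by its three nontrivial characters, so $\beta=0$. This proves the lemma under the first condition of (3.1).

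Now let $\beta$ be an odd, closed, anti-self-dual form on Taub–NUT with $|\beta|\le C\rho^{1-\delta}$. The form $\mathcal L_U\beta$ is closed and anti-self-dual, and

$$|\mathcal L_U\beta|\le C(|\nabla\beta|+|\nabla U||\beta|)\le C\rho^{-\delta}.$$

It is therefore a multiple of the invariant form $dU^\flat$. Its average over the circle action is zero, so it vanishes.

Consequently, $\beta(U,\cdot)=-d\psi$ for a smooth invariant function $\psi$ vanishing at the origin, and

$$\beta=d\psi\wedge\eta-V*d\psi.$$

The equation $d\beta=0$ says that $V\psi$ is harmonic on $\mathbb R^3\setminus0$. This function is $o(|x|^{-1})$ at the origin and grows at most like $|x|^{2-\delta}$, so it is affine. Thus $\psi$ is a linear combination of $1/V$ and the $x_a/V$. The forms given by $x_a/V$ are $j$-invariant, while $1/V$ gives the odd form $dU^\flat$. Hence $\beta$ is a multiple of $dU^\flat$. ∎

**Proposition 3.3** (Ancient solutions). *Let $h$ solve $\partial_th=\Delta_Lh-\Pi h$ on $N\times(-\infty,0]$ and satisfy (3.1) uniformly in time. Then $h=0$.*

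*Proof.* Since $\Pi h=O(\rho^{-2})$, interior estimates give $h=O(\rho^{1-\delta})$. Since $\Delta_L\Pi h=0$, the tensors $h_1=\Delta_Lh$ and $h_2=\Delta_Lh_1$ solve the heat equation of $\Delta_L$. The tensor $h_2=O(\rho^{-3-\delta})$ is bounded in $L^2$. The spectral theorem gives

$$\|\Delta_Lh_2(t)\|_{L^2}\le s^{-1}\|h_2(t-s)\|_{L^2}$$

for every $s>0$, so $h_2$ is independent of time. Then $h_1$ is affine in time and bounded, so it too is independent of time.

It follows that $h(t)-h(0)-th_1\in\mathcal K$. Dividing by $t$ and letting $t\to-\infty$ shows that $h_1\in\mathcal K$. Integration by parts now yields

$$\int_N|h_1|^2=\int_N\langle\Delta_Lh,h_1\rangle=\int_N\langle h,\Delta_Lh_1\rangle=0,$$

since the boundary terms at radius $r$ are bounded by $Cr^{-\delta}$. By Lemma 3.2, $h(t)\in\mathcal K$ for all $t$. The equation becomes $\partial_th=-h$, whose only bounded ancient solution is zero. ∎

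## 4. Instantons and immortal flows

This section proves that every hyperbolic configuration gives a stable family of immortal Ricci flows.

**Theorem 4.1** (Gluing). *The total space $M$ of a hyperbolic configuration carries a nonempty $C^2$-open set of smooth metrics whose Ricci flows $g(t)$ exist for all $t\ge0$ and have the following properties as $t\to\infty$.*

*(a) The curvature is uniformly bounded, and $\int_M|\mathrm{Ric}|^2\,dV\to0$.*

*(b) The volume is comparable to $t^{3/2}$, and $(M,g(t)/4t)$ converges to $(B,\gamma)$ in the Gromov–Hausdorff sense.*

*(c) There are a constant $\ell>0$ and points $p_q(t)$, $q\in S$, such that $(M,\ell^{-2}g(t),p_q(t))$ converges to $N_q$ in the smooth Cheeger–Gromov sense. Moreover, $|\mathrm{Rm}|\le C(1+d)^{-2}$, where $d$ is the distance to the nearest of these points.*

**4.1. The approximate flow.** After an isotopy, the charts of the configuration are normal coordinates $y$ for $\gamma$. Fix a small $r_0$ such that the balls $\{|y|<4r_0\}$ are disjoint. Choose a connection $\eta$ on $P$ which is the model connection over these balls. It is locally defined up to sign, so $\eta^2$ is globally defined. Fix $\delta$ with

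$$0<8\delta<\min(1,\lambda_1),$$

where $\lambda_1$ is the first positive eigenvalue of $-\Delta$ on $(Y,\gamma)$. The flow will start at a large time $t_0$. Constants $C$ are independent of $t_0$.

The motion of the nuts is encoded by moving the hyperbolic metric beneath them. Let $G=(G_q)$ assign to each nut an isometry of $\mathbb H^3$ close to the identity. Choose diffeomorphisms $\Psi_G$ of $B$, depending smoothly on $G$, with $\Psi_{\mathrm{id}}=\mathrm{id}$. They are to equal $G_q$ on the ball $\{|y|\le2r_0\}$ about each nut $q$, and the identity outside the concentric balls $\{|y|<3r_0\}$. The hyperbolic metric $\gamma_G=\Psi_G^*\gamma$ then equals $\gamma$ on every ball $\{|y|\le2r_0\}$.

Let $A_a=\partial/\partial y_a+O(|y|^2)$ be the Killing fields which generate translations through a nut. Continuous *velocities* $v_q(t)\in\mathbb R^3$ determine a path $G(t)$ by

$$G_q^{-1}\dot G_q=\frac1{2\sqrt t}\sum_av_{q,a}A_a,\qquad G_q(t_0)=\mathrm{id}.\tag{4.2}$$

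Set $v_q=0$ at cone points. The velocities are called *admissible* if $|v|\le t^{-1/2-\delta}$. In this case, $G(t)$ stays within $Ct_0^{-\delta}$ of the identity. The vector field $Z_B=(d\Psi_G)^{-1}\frac d{dt}\Psi_G$ satisfies $\partial_t\gamma_G=\mathcal L_{Z_B}\gamma_G$. On $\{|y|\le2r_0\}$ it is the Killing field in (4.2).

At time $t$, form $M$ by gluing $N_q$ to $P$ along $\{|x|>r_1,\ |y|<3r_0\}$ by the dilation $x=2\sqrt t\,y$. Let $\varphi_1(|x|)$ be a cutoff which is $0$ for $|x|\le r_1$ and $1$ for $|x|\ge2r_1$. Let $\varphi_2(|y|)$ be a cutoff which is $1$ for $|y|\le r_0$ and $0$ for $|y|\ge2r_0$. Away from the balls, $\varphi_1=1$ and $\varphi_2=0$.

Vector fields on the base are lifted horizontally. The manifolds at different times are identified by the flow of

$$\partial_t=\partial_t|_x+\frac{\varphi_1}{2t}\,x\cdot\partial_x,$$

which equals $\partial_t|_y$ where $\varphi_1=1$. Suppressing the index $q$, define

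$$\begin{aligned}\bar g&=\varphi_2\,g_N+\varphi_1\big(4t\gamma_G+\eta^2-\varphi_2(dx^2+\eta^2)\big),\\ Z&=\varphi_2\nabla^N(v\cdot x)+\varphi_1\big(Z_B-\varphi_2\,v\cdot\partial_x\big).\end{aligned}\tag{4.3}$$

Let $M_q$ be the region $\{|y|\le r_0\}$ about $q$, and extend $\rho$ by the value $2r_0\sqrt t$ outside these regions. If $q$ is a nut, then $j$ acts on $M_q$ and preserves $\bar g$ and $\partial_t$.

**Lemma 4.4** (Error estimate). *For admissible velocities,*

$$E:=-\partial_t\bar g-2\mathrm{Ric}(\bar g)+\mathcal L_Z\bar g-\varphi_2\,v\cdot\xi=O(t^{-1}\rho^{-1}).$$

*Moreover, $\partial_t\bar g$ and $\mathrm{Ric}(\bar g)$ are $O(t^{-1})$, $\mathrm{Rm}(\bar g)=O(\rho^{-2})$, and $Z=O(|v|)$.*

*Proof.* Note that $|v|/t\le Ct^{-1}\rho^{-1}$. Where $|x|\le2r_1$, one has

$$\bar g=g_N+O(t^{-1}),\qquad \partial_t\bar g=O(t^{-1}),\qquad Z=\nabla^N(v\cdot x)+O(|v|/t).$$

The claims follow there from (2.2).

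Suppose next that $\varphi_1=\varphi_2=1$. Over a ball of radius $\rho/2$, write $\eta=d\theta+O(\rho^{-1})$, and let $e=dx^2+d\theta^2$. Then $\bar g=e+a+b$, where

$$e+a=g_N,\quad a=O(\rho^{-1}),\qquad e+b=4t\gamma+d\theta^2,\quad b=O(\rho^2/t).$$

Both $e$ and $e+a$ are Ricci-flat, and $\mathrm{Ric}(e+b)=-2\gamma$. The remaining terms of $\mathrm{Ric}(\bar g)$ contain both $a$ and $b$, so

$$\mathrm{Ric}(\bar g)=-2\gamma+O(t^{-1}\rho^{-1}).$$

The tensor $\eta^2$ is constant in time at fixed $y$, and $g_N-dx^2-\eta^2=O(\rho^{-1})$ is constant in time at fixed $x$. Hence $\partial_t\bar g=4\gamma+O(t^{-1}\rho^{-1})$.

In the coordinates $(x,\theta)$, write $\nabla^N(v\cdot x)=v\cdot\partial_x+Z_1$ and $Z_B=v\cdot\partial_x+Z_2$. Then $Z_1=O(|v|/\rho)$ and $Z_2=O(|v|\rho^2/t)$, and

$$Z=v\cdot\partial_x+Z_1+Z_2+O(|v|\rho/t).$$

Since $Z_B$ is a Killing field of $e+b$,

$$\mathcal L_Z\bar g=v\cdot\xi+\mathcal L_{Z_1}b+\mathcal L_{Z_2}a+O(|v|/t)=v\cdot\xi+O(|v|/t).$$

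Finally, outside the regions $M_q$, $\rho$ is comparable to $\sqrt t$. The local metric $g_0=4t\gamma_G+d\theta^2$ solves $\partial_tg_0=-2\mathrm{Ric}(g_0)+\mathcal L_{Z_B}g_0$ exactly. The claims follow from

$$\bar g-g_0=O(\rho^{-1}),\quad\partial_t(\bar g-g_0)=O(t^{-1}\rho^{-1}),\quad Z-Z_B=O(|v|/\rho),\quad\varphi_2\xi=O(t^{-1}).\qquad∎$$

**4.2. The linear estimate.** Two weights are used:

$$w=t^{-3\delta/2}\rho^{-\delta},\qquad w_\sharp=\frac{\rho}{\sqrt t}\,w.\tag{4.5}$$

Both are comparable to $t^{-2\delta}$ where $\rho$ is comparable to $\sqrt t$. Everywhere $w_\sharp\le Cw$, and on the cores $w_\sharp$ is smaller by a factor of order $\sqrt t$.

Work on a time interval $[t_0,t_1]$, and fix a small $\epsilon>0$. The *box* at $(p,t)$ is the ball of radius $\epsilon\rho$ about $p$, times the interval $[t-\epsilon^2\rho^2,t]\cap[t_0,t_1]$, where $\rho=\rho(p,t)$. Pull back by the exponential map of $\bar g(t)$, which unwraps the short fibers, and rescale parabolically so that $\rho=1$. By Lemma 4.4, $\bar g$ is then uniformly equivalent to the Euclidean metric, has bounded spatial derivatives, and is uniformly Lipschitz in time.

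On the rescaled box, let $|h|_2$ be the sum of the $C^0$-norms of $h,\nabla h$ and the $L^7$-norms of $\nabla^2h,\partial_th$. For a source term $f$, let $|f|_0$ be the $L^7$-norm of $\rho^2|f|$. For $i=0,2$, set

$$\|h\|_i=\sup\frac{|h|_i}{w}+\sup\frac{|h^\sharp|_i}{w_\sharp}.$$

The first supremum is over all boxes. The second is over boxes centered in the regions $\{|y|\le r_0/2\}$ about the nuts. The norm $\|h\|_{\rm in}$ is defined in the same way from the rescaled $C^2$-norms of $h(t_0)$.

Besides the positions of the nuts, the length of the fiber is a neutral mode. To control it, choose a smooth function $\vartheta\ge0$ on $B$ with $\int\vartheta\,dV_\gamma=1$, supported away from the balls $\{|y|<4r_0\}$. Let $u_h$ be the fiberwise average of $h(U,U)$, where $U$ is vertical and $\eta(U)=\pm1$. Define

$$\kappa(h)=-\frac1t\int_B\vartheta\,u_h\,dV_\gamma,\qquad Lh=\partial_th-\Delta_Lh+\varphi_2\Pi h-\kappa(h)\bar g.\tag{4.6}$$

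Here $\Delta_L$ is taken with respect to $\bar g$, and the term $\varphi_2\Pi h$ is summed over the nuts.

**Proposition 4.7.** *There is a constant $C_0\ge1$ such that, for all sufficiently large $t_0$, all finite $t_1>t_0$, all admissible velocities, and all smooth $h$,*

$$\|h\|_2\le C_0\big(\|Lh\|_0+\|h\|_{\rm in}\big).$$

*Proof.* Let $\mathfrak m$ be the larger of $\sup|h|/w$ and $\sup|h^\sharp|/w_\sharp$. Since $\Pi h=\frac12\Pi h^\sharp$, the nonlocal terms satisfy

$$\rho^2|\Pi h|\le C\mathfrak m\,w_\sharp\,\rho^{\delta-1},\qquad \rho^2|\kappa(h)|\le C\mathfrak m\,w_\sharp\,(\rho/\sqrt t)^{1+\delta}.\tag{4.8}$$

On the region $M_q$ about a nut, the odd part satisfies

$$\partial_th^\sharp-\Delta_Lh^\sharp+\Pi h^\sharp=(Lh)^\sharp.$$

Local parabolic $L^p$-estimates, applied to $h$ and to $h^\sharp$, therefore give

$$\|h\|_2\le C(\mathfrak m+\|Lh\|_0+\|h\|_{\rm in}).$$

It remains to bound $\mathfrak m$.

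If no bound holds, there is a sequence of examples with $t_0\to\infty$, $\mathfrak m=1$, and $\|Lh\|_0+\|h\|_{\rm in}\to0$. Choose points $(p_*,t_*)$ at which $|h|\ge w/2$ or $|h^\sharp|\ge w_\sharp/2$, and let $\rho_*=\rho(p_*,t_*)$. Rescale parabolically by $\rho_*$, and divide the tensor in question by its weight at $(p_*,t_*)$.

The bound on $\|h\|_2$ gives equicontinuity up to the initial time. Thus a subsequence converges locally uniformly, for times up to $t_*$, to a nonzero limit. If the initial time remains visible in the limit, then the limit vanishes at that time and is extended by zero to earlier times. If $\rho_*\to\infty$, the rescaled fibers shrink to points, so the limit on the local covers is invariant in the fiber direction. After passing to a further subsequence, there are three cases.

*Case 1: $\rho_*$ is bounded.* The limit is defined on $N_q\times(-\infty,0]$ and satisfies (3.1). By (4.8), the term with $\kappa$ disappears, so the limit solves $\partial_th=\Delta_Lh-\Pi h$. This contradicts Proposition 3.3.

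*Case 2: $\rho_*\to\infty$ and $\rho_*/\sqrt{t_*}\to0$.* By (4.8), both nonlocal terms disappear. At a cone point, pass to the double cover. The components of the limit in the coframe $dx_a,\eta$ solve the heat equation on $(\mathbb R^3\setminus0)\times(-\infty,0]$. They are bounded by $C|x|^{-\delta}$ or by $C|x|^{1-\delta}$.

The singularity at the origin is removable: cutting off a test function at radius $r$ produces an error of at most $Cr^{1-\delta}$. By the gradient estimate, an ancient solution whose growth is sublinear, uniformly in time, is constant. Either bound forces the constant to be zero, a contradiction.

*Case 3: $\rho_*$ is comparable to $\sqrt{t_*}$.* The two weights are comparable, so it suffices to show that the limit of $t_*^{2\delta}h$ vanishes. Put $s=t/t_*$ and lift to $Y$. Since $\gamma_G\to\gamma$, the background converges to $g_0=4s\gamma+d\theta^2$. For $0<s\le1$, the limit satisfies

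$$\partial_sh=\Delta_Lh+\kappa(h)g_0,\qquad |h|_{g_0}\le Cs^{-2\delta}\operatorname{dist}_\gamma(\cdot,S)^{-\delta}.$$

The singularities are again removable. Write $h=k+2\alpha\,d\theta+u\,d\theta^2$, with $k,\alpha,u$ defined on $Y$. In the $L^2$-norm of $\gamma$,

$$\|u\|\le Cs^{-2\delta},\qquad\|\alpha\|\le Cs^{1/2-2\delta},\qquad\|k\|\le Cs^{1-2\delta}.$$

The part $u_0$ of $u$ with mean zero solves $4s\,\partial_su_0=\Delta_\gamma u_0$. So $s^{\lambda_1/4}\|u_0\|$ is nonincreasing. It tends to zero as $s\to0$, hence $u_0=0$. Then $u'=\kappa=-u/s$, and the bound on $u$ gives $u=\kappa=0$.

The 1-form $\alpha$ solves the Hodge heat equation. So $\|\alpha\|$ is nonincreasing, and it tends to zero as $s\to0$. Hence $\alpha=0$.

Finally, $4s\,\partial_sk=\Delta_L^\gamma k$. On multiples of $\gamma$, the operator $\Delta_L^\gamma$ is the scalar Laplacian. On traceless tensors it is $\Delta+6$, and integration by parts gives

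$$\|\nabla k\|^2=\tfrac12\|\nabla_ik_{jl}-\nabla_jk_{il}\|^2+\|\operatorname{div}k\|^2+3\|k\|^2.$$

Thus $\Delta_L^\gamma\le3$, and $s^{-3/4}\|k\|$ is nonincreasing. It tends to zero as $s\to0$, because $2\delta<1/4$. So $k=0$, a contradiction. ∎

**4.3. The nonlinear flow.** The nonlocal terms in (4.6) are now realized by a diffeomorphism and a rescaling.

*Proof of Theorem 4.1.* Let $W^k=g^{ij}(\Gamma_{ij}^k-\bar\Gamma_{ij}^k)$ be DeTurck's vector field, and write $h=g-\bar g$. Consider the system for $(g,G)$ consisting of (4.2) and

$$\partial_tg=-2\mathrm{Ric}(g)+\mathcal L_{W+Z}\,g+\kappa(h)g,\qquad v_{q,a}=-\int_{N_q}\langle h,\xi_a^*\rangle.\tag{4.9}$$

This is a strictly parabolic quasilinear equation, coupled to an ODE and to finitely many bounded linear functionals of $h$. The usual contraction argument gives a smooth solution for a short time. Parabolic regularity continues it for as long as $\|h\|_2\le1$ and $G$ stays near the identity.

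Since $v\cdot\xi=-\Pi h$, the equation for $h$ is

$$Lh=E+\mathcal Q(h)+\mathcal L_Zh+\kappa(h)h.\tag{4.10}$$

Here $\mathcal Q(h)=h*\nabla^2h+\nabla h*\nabla h+\mathrm{Rm}*h*h$ is the nonlinear part of the Ricci–DeTurck operator, with coefficients depending smoothly on $h$.

Take any initial metric with $\|h\|_{\rm in}<1/(4C_0)$. This is a nonempty $C^2$-open condition. Suppose that $\|h\|_2\le1$ on $[t_0,t_1]$, as is the case for $t_1$ close to $t_0$. The bound on $h^\sharp$ gives

$$|v|\le Ct^{-1/2-3\delta/2},$$

so the velocities are admissible when $t_0$ is large. Lemma 4.4 and (4.8) give

$$|E|_0\le C\rho/t\le Ct^{2\delta-1/2}w_\sharp,\qquad|\mathcal L_Zh|_0\le C|v|\rho w\le Ct^{-3\delta/2}w_\sharp,\qquad|\kappa(h)h|_0\le Cww_\sharp.$$

These three terms are small compared with the smaller weight, so their odd parts need no separate estimate. For the remaining term, $j$ preserves $\bar g$, so $\mathcal Q(h)^\sharp=\mathcal Q(h)-\mathcal Q(j^*h)$. Therefore

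$$|\mathcal Q(h)|_0\le C|h|_2^2\le Cw^2,\qquad|\mathcal Q(h)^\sharp|_0\le C(|h|_2+|j^*h|_2)\,|h^\sharp|_2\le Cww_\sharp.$$

Proposition 4.7 now implies

$$\|h\|_2\le\tfrac14+C\big(t_0^{2\delta-1/2}+t_0^{-3\delta/2}\big)\le\tfrac12$$

for large $t_0$. By continuity, the solution exists for all $t\ge t_0$, with $\|h\|_2\le\frac12$.

The terms $E$, $\varphi_2\Pi h$ and $\kappa(h)\bar g$ are $O(w\rho^{-2})$. Differentiating (4.10) in space and repeating the interior estimates gives $h=O(w)$ for $t\ge2t_0$. With Lemma 4.4, this yields

$$|\mathrm{Rm}(g)|\le C\rho^{-2},\qquad|\mathrm{Ric}(g)|\le C(t^{-1}+t^{-3\delta/2}\rho^{-2}).$$

The volume is comparable to $t^{3/2}$, and $\int_M\rho^{-4}dV\le C$. Hence

$$\int_M|\mathrm{Ric}|^2\,dV\le C(t^{-1/2}+t^{-3\delta}).$$

Since $w\to0$ uniformly, and $\gamma_G$ is isometric to $\gamma$, the limits in (b) and (c) can be read off from (4.3).

It remains to return to the Ricci flow. Let $\Phi_t$ be the flow of $-(W+Z)$ starting at time $t_0$, and set

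$$\Lambda(t)=\exp\Big(-\int_{t_0}^t\kappa\Big),\qquad\tau=\int_{t_0}^t\Lambda.$$

Then $\Lambda\Phi_t^*g$ is a Ricci flow in the time $\tau$, with the given initial metric. Since $|\kappa|\le Ct^{-1-2\delta}$, the factor $\Lambda$ converges to some $\ell^2>0$, and $\tau/t\to\ell^2$. This flow is therefore immortal and satisfies (a), (b) and (c). ∎

## 5. Smooth structures

This section produces hyperbolic configurations with prescribed topology. The idea is to do surgery on a knot which bounds a disk through all the cone points. Such a knot is trivial as far as $\pi_1(|B|)$ is concerned, yet its complement in the orbifold can be hyperbolic.

Let $q_1,\dots,q_m\in Y$ be the fixed points of $\iota$. The number $m$ is even, because $m$ projective planes bound a compact 3-manifold. Call the configuration *balanced* if there are paths $a_i$ in $Y$, from a common base point to $q_i$, such that

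$$\sum_{i=1}^m(-1)^i(a_i-\iota a_i)=0\quad\text{in }H_1(Y;\mathbb Z).\tag{5.1}$$

The proof below uses a theorem of Myers [My93, Thm. 1.1]. In a compact, connected 3-manifold with no sphere or projective plane in its boundary, every proper arc is homotopic, relative to its endpoints, to an arc with *excellent* exterior. Excellent means that the exterior is $P^2$-irreducible, boundary-irreducible and Haken, is not a ball, and that every proper incompressible surface of zero Euler characteristic in it is boundary-parallel. By Thurston's hyperbolization theorem [Th82], an excellent manifold whose boundary components have negative Euler characteristic is hyperbolic with totally geodesic boundary.

**Proposition 5.2** (Hyperbolization). *Consider a configuration with at least one nut and $m\ge4$ cone points, whose total space $M$ is simply-connected and spin. There is an orientation-preserving knot $c\subset B\setminus S$, with meridian $\mu$ and a longitude $\lambda$, with the following properties. Let $M_n$ be the total space obtained by Dehn surgery on $c$ with slope $\mu+n\lambda$.*

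*(a) The new configuration is hyperbolic for all large $n$.*

*(b) For even $n$, the manifold $M_n$ is homeomorphic to $M$.*

*(c) The lifts of $\lambda$ are null-homotopic in $M\setminus T_c$. If the original configuration is balanced, then $c$ can be chosen so that $T_c$ is null-homologous.*

*Proof.* Choose paths $a_i$, satisfying (5.1) in the balanced case. In general position, they project to an embedded tree in $B$ with one interior vertex, whose legs end at the cone points. Regard it as a planar tree, with legs in the cyclic order $1,\dots,m$. Split the interior vertex into two vertices joined by an edge, the first carrying legs $1$ and $2$.

The exterior of the two resulting subtrees has no sphere or projective plane in its boundary. By Myers' theorem, the joining edge can be homotoped so that the exterior $Q$ of the whole tree is excellent. Since $\chi(\partial Q)=2-m<0$, the preimage $\tilde Q\subset Y$ is hyperbolic with totally geodesic boundary. In particular, $\tilde Q$ is irreducible and boundary-irreducible, and contains no essential annulus or torus.

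Thicken the tree to an embedded disk $D\subset|B|$ which induces the given planar structure and avoids the nuts. Near each cone point, $D$ is to be the quotient of a plane through the origin. Let $c=\partial D$, and let $\lambda$ be the longitude determined by $D$.

The preimage $F\subset Y$ of $D$ is the double cover of a disk branched at $m$ points. It is an orientable surface of genus $(m-2)/2\ge1$, with two boundary components interchanged by $\iota$. Hence $c$ is orientation-preserving.

*Proof of (a).* Let $Y_c$ be the exterior of the link $\partial F$. A regular neighborhood of the preimage of the tree is $F\times[-1,1]$. Thus $\partial\tilde Q$ consists of two copies $F_\pm$ of $F$ and two annuli $A_1,A_2$, and $Y_c$ is obtained from $\tilde Q$ by identifying $F_+$ with $F_-$.

The surfaces $F_\pm$ are incompressible in $\tilde Q$. It follows that $Y_c$ is irreducible, that $F$ is incompressible, and that $\pi_1(\tilde Q)$ injects into $\pi_1(Y_c)$. The latter group thus contains the fundamental group of the closed surface $\partial\tilde Q$, of genus $m-1\geq 3$. So $Y_c$ is not Seifert fibered.

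Let $\Sigma\subset Y_c$ be an incompressible torus, isotoped to meet $F$ in as few circles as possible. It cannot lie in $\tilde Q$. Hence $F$ cuts it into incompressible annuli in $\tilde Q$, each parallel to an annulus in $\partial\tilde Q$. By minimality, the latter annulus does not lie in $F_\pm$, so it contains $A_1$ or $A_2$. It cannot contain both, because $F$ is not an annulus. It is therefore a collar neighborhood of one $A_i$.

Consecutive annuli of $\Sigma$ share a boundary circle, so $i$ is the same for all of them. Thus $\Sigma$ is homotopic into $\partial Y_c$, and hence boundary-parallel. By Thurston's hyperbolization theorem, the interior of $Y_c$ is hyperbolic of finite volume. His hyperbolic Dehn filling theorem gives (a).

*Proof of (b).* The disk $D$ shows that $\lambda$ is trivial in $\pi_1(|B|\setminus c)$. Killing $\mu\lambda^n$ in this group is therefore the same as killing $\mu$. By Lemma 2.4, $\pi_1(M_n)\cong\pi_1(M)=1$.

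The manifold $M_n$ is obtained from $M$ by regluing $T^2\times D^2$, which preserves $\chi$ and $\sigma$. For even $n$, the regluing map is a linear automorphism of $T^3$ congruent to the identity modulo 2. It fixes every spin structure of $T^3$, so $M_n$ is spin. The intersection forms of $M$ and $M_n$ are then even, with the same rank and signature. By Donaldson's theorem they are indefinite or zero, hence isomorphic. Freedman's theorem gives (b); see [GS99, Ch. 1].

*Proof of (c).* The first claim follows from Lemma 2.4. The homology class of a component of $\partial F$ depends only on the planar tree and the homotopy class of its embedding. For the original tree, this component runs over the edges $a_i-\iota a_i$ in order, with alternating directions. Up to sign, its class is thus the left side of (5.1).

If this class vanishes, the component bounds a 2-chain in $Y$ missing the preimage of $S$. The pullback of $P$ to $Y$ has oriented fibers. Its restriction to the 2-chain therefore maps to a 3-chain in $M$ bounded by $T_c$. ∎

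The first application determines which spin homeomorphism types of nonzero signature occur. Let $\mathrm R_+$ denote the positive part of the scalar curvature.

**Theorem 5.3** (Converse of the Hitchin–Thorpe inequality). *For a closed, simply-connected, spin 4-manifold $M$ with $\sigma\ne0$, the following are equivalent.*

*(i) $2\chi\ge3|\sigma|$.*

*(ii) Some smooth manifold homeomorphic to $M$ carries an immortal Ricci flow with $\int\mathrm R_+^2\,dV\to0$.*

*(iii) Some smooth manifold homeomorphic to $M$ carries a nonempty $C^2$-open set of metrics whose Ricci flows are immortal, have bounded curvature, and satisfy $\int|\mathrm{Ric}|^2\,dV\to0$.*

*Proof.* Clearly (iii) implies (ii), and (ii) implies (i) by Proposition A.1. Assume (i). By Rokhlin's theorem, after a choice of orientation,

$$\sigma=-16p,\qquad\chi=24p+2k$$

for integers $p\ge1$ and $k\ge0$.

Let $X$ and $T_z$ be as in Example 2.5. Remove from $X$ neighborhoods of $p-1$ parallel copies of $T_z$. To each boundary component, attach a copy of $X\setminus\nu(T_z)$ by the linear map of $T^3$ which reverses the meridian and fixes the other two circles. This is a map of circle bundles, so the result $X_p$ is the total space of a configuration, with $8p$ cone points.

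The fundamental group of the complement of the tori is normally generated by their meridians, which die in the simply-connected pieces attached. The gluing maps are the identity modulo 2, so they match the spin structures. Thus $X_p$ is simply-connected and spin, with $\chi=24p$ and $\sigma=-16p$. Proposition 5.2 gives a hyperbolic configuration whose total space $X_p'$ is homeomorphic to $X_p$.

The diagonal rotation of $S^2\times S^2$ is free away from four fixed points, and its orbit space is $S^3$. An equivariant connected sum at a nut therefore adds two nuts to a configuration and leaves the base unchanged. Hence $X_p'\#k(S^2\times S^2)$ is the total space of a hyperbolic configuration. It is homeomorphic to $M$ by Freedman's theorem, and Theorem 4.1 gives (iii). ∎

**Corollary 5.4.** *Let $M$ be any closed, simply-connected, smooth, spin 4-manifold. For all large $k$, the smooth manifold $M\#k(S^2\times S^2)$ carries a nonempty $C^2$-open set of metrics whose Ricci flows are immortal and have bounded curvature.*

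*Proof.* Let $X_0$ be the double of $X\setminus\nu(T_z)$. It is the total space of a configuration, and is simply-connected and spin with $\sigma=0$. Define $X_0'$ by Proposition 5.2. Orient $M$ so that $\sigma(M)=-16p$ with $p\ge0$. The intersection forms of $M$ and $X_p'$ become isomorphic after adding hyperbolic summands. By Wall's theorem [Wa64], for all large $k$ the manifold $M\#k(S^2\times S^2)$ is diffeomorphic to some $X_p'\#k'(S^2\times S^2)$. Theorem 4.1 applies to the latter. ∎

**5.1. Exotic K3s.** Three facts about the Seiberg–Witten invariant $\mathrm{SW}$ of manifolds with $b^+>1$ are needed.

*Knot surgery* ([FS98], in the form of [FS09, Lecture 3]). Let $T\subset X$ be a homologically essential torus of square zero, with $X$ and $X\setminus T$ simply-connected. For a knot $K\subset S^3$, form $X_K$ by replacing a neighborhood of $T$ with $S^1\times(S^3\setminus\nu(K))$, matching the longitude of $K$ with the meridian of $T$. Then $X_K$ is homeomorphic to $X$, and

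$$\mathrm{SW}_{X_K}=\mathrm{SW}_X\cdot\Delta_K(e^{2[T]}),$$

where $\Delta_K$ is the symmetrized Alexander polynomial.

*Torus surgery* ([MMS97], in the form of [FPS07, proof of Thm. 1]). Let $T\subset M$ be a null-homologous torus with meridian $\mu$. Let $\lambda$ be a push-off of a primitive loop of $T$ which is null-homologous in $M\setminus T$. Let $M_n$ be the surgery on $T$ which kills $\mu+n\lambda$. Under the natural identification of $H^2(M_n)$ with $H^2(M)$,

$$\mathrm{SW}_{M_n}=\mathrm{SW}_M+n\,s$$

for an integer-valued function $s$ independent of $n$.

*Symplectic structures.* On a symplectic manifold, $\mathrm{SW}$ takes the value $\pm1$ [Ta94]. On a manifold containing an embedded sphere of positive square, it vanishes identically [GS99, §2.4].

**Theorem 5.5** (Immortal flows on exotic K3s). *There are infinitely many pairwise non-diffeomorphic smooth manifolds homeomorphic to the K3 surface, none of which admits a symplectic or complex structure, with the following property. Each carries a nonempty $C^2$-open set of metrics whose Ricci flows are immortal and satisfy (a), (b) and (c) of Theorem 4.1, with sixteen Taub–NUT and eight Atiyah–Hitchin bubbles.*

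*Proof.* For $l\ge2$, let $K$ be a twist knot with

$$\Delta_K(t)=lt-(2l-1)+lt^{-1}.$$

Perform knot surgery on the torus $T_z\subset X$ of Example 2.5. This replaces the solid torus $\nu(z)$ in the base by the exterior of $K$. So $X_K$ is the total space of a configuration with eight cone points and sixteen nuts. Since $\mathrm{SW}_X=1$, the nonzero values of $|\mathrm{SW}_{X_K}|$ are $l$ and $2l-1$.

This configuration is balanced. To see this, begin with $T^3=\mathbb R^3/\mathbb Z^3$. Lift paths $a_i$ to $\mathbb R^3$ with a common initial point, and let $\tilde q_i\in\frac12\mathbb Z^3$ be their endpoints. The left side of (5.1) is $\sum(-1)^i2\tilde q_i$. It lies in $2\mathbb Z^3$, because the vectors $2\tilde q_i$ represent all eight classes modulo 2. Changing $a_1$ by a loop changes the sum by an arbitrary element of $2\mathbb Z^3$, so the sum can be made zero.

The paths may be taken to miss the two solid tori above $\nu(z)$. Replacing these solid tori by knot exteriors does not change first homology. Thus (5.1) continues to hold for $X_K$.

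Apply Proposition 5.2 to $X_K$, with $n\ge3l$ even and large. The manifold $M_n$ is homeomorphic to K3 and is the total space of a hyperbolic configuration. Theorem 4.1 therefore applies to it. By Proposition 5.2(c),

$$\mathrm{SW}_{M_n}=\mathrm{SW}_{X_K}+n\,s.$$

Where $s=0$, the invariant is unchanged. Where $s\ne0$, its absolute value is at least $n-(2l-1)\ge l$. Hence $\mathrm{SW}_{M_n}$ is not identically zero, and all its nonzero values have absolute value at least $l$. As $l\to\infty$, infinitely many diffeomorphism types occur.

Since $l\ge2$, no symplectic structure induces the given orientation of $M_n$. The preimage of an arc between two nuts is still a sphere of square $-2$, so none induces the opposite orientation either. Finally, a simply-connected compact complex surface is Kähler, so $M_n$ is not complex. ∎

The theorem identifies the singularities whose existence was proven in [Ba22].

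**Corollary 5.6.** *For the initial metrics of Theorem 5.5, the volume-normalized Ricci flow exists for all time, and its curvature is unbounded as time tends to infinity. At the scale of the maximal curvature, its nonflat limits are sixteen Taub–NUT spaces and eight Atiyah–Hitchin spaces.*

*Proof.* By Theorem 4.1(b), normalization multiplies the metric by a factor comparable to $t^{-3/4}$. The normalized time is thus comparable to $t^{1/4}$, and the maximal normalized curvature to $t^{3/4}$. The limits are given by Theorem 4.1(c). ∎

**Remark 5.7.** The manifolds of Theorem 5.5 differ from the knot surgery manifolds $X_K$ by one torus surgery. The argument does not decide whether $X_K$ itself carries an immortal flow, since its base is not hyperbolic. It also leaves open whether the condition on $\mathrm R_+$ can be removed from Theorem 5.3(ii).

## A. Appendix

The following is a variant of the argument of [FZZ08, ZZ09].

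**Proposition A.1** (Hitchin–Thorpe inequality). *If a closed, oriented 4-manifold carries an immortal Ricci flow with $\int\mathrm R_+^2\,dV\to0$, then $2\chi\ge3|\sigma|$.*

*Proof.* The volume $\mathcal V(t)$ satisfies

$$\mathcal V'=-\int\mathrm R\,dV,\qquad\mathcal V''=\int\big(\tfrac12\mathrm R^2-2|\mathrm{Ric}^\circ|^2\big)\,dV.$$

The Chern–Gauss–Bonnet and signature formulas give

$$16\pi^2(2\chi-3|\sigma|)\ge\int\big(\tfrac16\mathrm R^2-2|\mathrm{Ric}^\circ|^2\big)\,dV=\mathcal V''-\frac13\int\mathrm R^2\,dV.$$

By the maximum principle, $\mathrm R\ge-2/t$. Hence $\mathcal V\le Ct^2$ for $t\geq1$, and the Cauchy–Schwarz inequality gives $\int\mathrm R_+\,dV=o(t)$. The negative part of the scalar curvature therefore satisfies

$$\int\mathrm R_-^2\,dV\le\frac2t\Big(\mathcal V'+\int\mathrm R_+\,dV\Big)=\frac{2\mathcal V'}t+o(1).$$

If $2\chi<3|\sigma|$, it follows that $(t^{-2/3}\mathcal V')'\le-\varepsilon t^{-2/3}$ for some $\varepsilon>0$ and all large $t$. Then $\mathcal V'\to-\infty$, which contradicts $\mathcal V>0$. ∎
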